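# Isomorphisms of universal sofic groups and of rank ultraproducts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every isomorphism between universal sofic groups lifts, after a negligible change of degree, to an isomorphism between ordinary ultraproducts of symmetric groups. This gives a complete isomorphism invariant. The same invariant can be recovered from rank-metric ultraproducts of complex matrix algebras and of general linear groups. As a consequence we determine the number of universal sofic, hyperlinear and linear sofic groups, and of rank ultraproducts, along every computably bounded increasing sequence of dimensions, whether or not the Continuum Hypothesis holds.

## 1. Introduction

Let $\mathcal U$ be an ultrafilter on any set, and let $N=(n_i)_{\mathcal U}$ be an infinite element of $\mathbb N^{\mathcal U}$. We write:

- $\mathrm{Sym}(N)$ for the ordinary ultraproduct of the groups $\mathrm{Sym}(n_i)$;
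- $S(N)$ for their ultraproduct in the normalized Hamming metric, a *universal sofic group*;
- $U(N)$ for the normalized Hilbert–Schmidt ultraproduct of the unitary groups, a *universal hyperlinear group*;
- $R(N)$ for the ultraproduct of the rings $\mathrm{Mat}_{n_i}(\mathbb C)$ in the normalized rank metric;
- $G(N)=R(N)^\times$ for the rank ultraproduct of the groups $\mathrm{GL}_{n_i}(\mathbb C)$, a *universal linear sofic group* [AP].

Throughout, $M$ is an infinite element of a second ultrapower $\mathbb N^{\mathcal V}$. We write $M'\sim M$ if $M'\in\mathbb N^{\mathcal V}$ and $M'/M$ is infinitely close to $1$. Adding or deleting coordinates then identifies $S(M')$ with $S(M)$, and $R(M')$ with $R(M)$. The symbol $\cong$ means isomorphism of abstract groups or rings.

### Previous results

If CH fails, Thomas [Th] showed that there are $2^{\mathfrak c}$ universal sofic groups. Under the same hypothesis, Lupini [Lu, Theorem 3.1 and Proposition 4.1] obtained $2^{\mathfrak c}$ isomorphism types for each of $S$, $U$ and $R$, along every increasing sequence of dimensions.

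In ZFC, Alekseev and Thom [AT1] obtained $\mathfrak c$ universal sofic groups. Ando and Goldbring [AG], and independently Alekseev and Thom [AT2], obtained $\mathfrak c$ universal hyperlinear groups. Moreover, tracial matrix ultraproducts have trivial fundamental group [AG] and determine the corresponding universal sofic groups [AT2]. These counts use the freedom to choose the dimensions. De Bondt and Thom [DT] proved it consistent that some universal sofic group has only inner automorphisms.

To my knowledge, no complete invariant for $S(N)$ was known in ZFC. For $R$ and $G$, I know of no earlier ZFC proof that there are even two isomorphism types.

### New results

**Theorem A.** *Every isomorphism $S(N)\to S(M)$ is induced by an isomorphism $\mathrm{Sym}(N)\to\mathrm{Sym}(M')$ for some $M'\sim M$. Moreover,*
$$S(N)\cong S(M)\iff \mathrm{Sym}(N)\cong\mathrm{Sym}(M')\ \text{ for some } M'\sim M.$$

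**Theorem B.** *If $R(N)\cong R(M)$ or $G(N)\cong G(M)$, then $\mathrm{Sym}(N)\cong\mathrm{Sym}(M')$ for some $M'\sim M$.*

**Theorem C.** *Let $k_1<k_2<\cdots$ be positive integers bounded above by a computable function of the index. Let $N=(k_n)_{\mathcal U}$, where $\mathcal U$ ranges over the nonprincipal ultrafilters on $\mathbb N$. For each of the four families $S(N)$, $U(N)$, $G(N)$, $R(N)$, the number of isomorphism types is exactly $\mathfrak c$ if CH holds, and $2^{\mathfrak c}$ otherwise.*

Some hypothesis on the sequence is necessary. Every sequence has a subsequence along which the continuous theories converge, and under CH that subsequence gives only one isomorphism type.

**Theorem D.** *Suppose that $N$ and $M$ lie in the same ultrapower and that $M/N$ has standard part $t\in(0,\infty)$. If $R(N)\cong R(M)$, $G(N)\cong G(M)$ or $S(N)\cong S(M)$, then $t=1$. In particular, $R(N)$ is not isomorphic to any of its proper corners, nor to $\mathrm{Mat}_q(R(N))$ for $q\ge2$.*

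I do not prove the converse of Theorem B, or a complete classification of the groups $U(N)$. The unitary case of Theorem C uses [AT2].

### Method

We interpret the exact structure, before negligible errors are discarded, inside its metric quotient. For permutations we use tensor codes and short PCPs of proximity. For matrices we use Reed–Solomon codes.

The idea of transporting discrete definable sets through an isomorphism appears in [AT1, AG, DT]. In [DT], locally testable codes are used for this purpose. Our main new step is to make every individual coordinate of a positive-rate code definably readable. The use of tensor codes to save proof length is inspired by [RR].

## 2. Preliminaries

An *internal* object is an ultraproduct of ordinary objects, and a *hyperfinite* set is an ultraproduct of finite sets. We apply finite results to internal objects by Łoś's theorem. Our ultrafilters are countably incomplete, so countable saturation holds.

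For hyperfinite $X$, let $\mathcal P(X)$ and $\mathrm{Sym}(X)$ denote its internal subsets and internal permutations. Put $\mu(B)=\operatorname{st}(|B|/|X|)$, and let $\mathcal B(X)$ be $\mathcal P(X)$ modulo null sets. This is the Loeb measure algebra, a complete Boolean algebra. Brackets denote classes in metric quotients, and $o(N)$ denotes an infinitesimal multiple of $N$.

### 2.1 Definability

A *predicate* is a uniform limit of continuous-logic formulas with parameters. A *zero set* is the set of zeros of a predicate. A nonempty closed set is *definable* if the distance to it is a predicate. Isomorphisms of metric structures preserve these notions.

We use the following standard facts about countably saturated structures [BBHU, §§9, 11].

- Zero sets are closed under finite unions, countable intersections, existential quantification, and universal quantification over definable sets.
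- A bounded function whose sets $\{\le t\}$ and $\{\ge t\}$ are all zero sets is a predicate.
- One may adjoin an *imaginary sort*, the quotient of a product of sorts by a pseudometric that is a predicate. An isomorphism carries it to an imaginary sort of the target.

Call a set *discrete* if its distinct points are at distance at least some fixed real $\delta>0$.

**Lemma 2.1.** *The following hold in a metric ultraproduct and in its imaginary sorts.*

1. *A nonempty zero set is definable if and only if it is the image of an internal set.*
2. *A discrete definable set is canonically an internal set. Definable relations between such sets are internal. A map from such a set to any sort has an internal lift if its graph is definable.*
3. *In $R(N)$, these internal sets and lifts can be chosen semialgebraic at each index.*

*Proof.* By diagonalization, every predicate $\varphi$ is the standard part of an internal function $\tilde\varphi$ given at each index by a single formula. In an imaginary sort, we use such a lift of the pseudometric in place of the internal metric.

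(1) Suppose that the zero set $D$ of $\varphi\ge0$ is the image of an internal set. By saturation, for every $\varepsilon>0$ there is $\delta>0$ such that $\varphi(x)<\delta$ implies $d(x,D)<\varepsilon$. This is the criterion for definability in [BBHU, §9].

Conversely, let $\varphi=d(\cdot,D)$ be a predicate. The internal statement
$$\forall x\,\exists y\quad \tilde\varphi(y)\le\varepsilon\ \text{ and }\ d(x,y)\le\tilde\varphi(x)+\varepsilon$$
holds for all real $\varepsilon>0$, hence for some infinitesimal $\varepsilon$. Then $D$ is the image of $\tilde D=\{\tilde\varphi\le\varepsilon\}$.

(2) On $\tilde D$, the relation $d<\delta/2$ is an internal equivalence relation with quotient $D$. The same inequality internally identifies the quotients of any two lifts. For relations apply (1). For a map, apply (1) to its graph and use internal choice.

(3) By Tarski–Seidenberg, a formula on $\mathrm{Mat}_n(\mathbb C)$ takes finitely many values and has semialgebraic level sets. Use semialgebraic choice in (2). ∎

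Thus, to prove that the image of an internal set or relation is definable, it suffices to show that it is a zero set.

### 2.2 Admissible bijections

Let $X,X'$ be infinite hyperfinite sets, possibly over different ultrafilters. Call a bijection $f:X\to X'$ *admissible* if $f\,\mathrm{Sym}(X)f^{-1}=\mathrm{Sym}(X')$.

**Lemma 2.2.** *Every isomorphism $\mathrm{Sym}(X)\to\mathrm{Sym}(X')$ is conjugation by an admissible bijection. An admissible bijection and its inverse preserve internal sets and null sets, and so induce an isomorphism $S(|X|)\cong S(|X'|)$.*

*Proof.* The transpositions are exactly the involutions $t$ with $(tt')^6=1$ for every conjugate $t'$. Indeed, for any other involution one can make $tt'$ contain a 4-cycle or a 5-cycle. Points correspond equivariantly to the infinite maximal sets of pairwise noncommuting transpositions. This proves the first assertion.

The internal sets are the singletons and the supports of internal permutations. An internal set is null exactly when it has $q$ disjoint translates for every standard $q$. ∎

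**Lemma 2.3.** *Let $f:X\to X'$ be admissible, let $Y$ be hyperfinite, and let $\eta:Y\to X'$ be internal. Suppose that $[B]\mapsto[\eta^{-1}f(B)]$ is a measure-preserving isomorphism $\mathcal B(X)\to\mathcal B(Y)$. Then $\eta$ restricts to a bijection between conull internal sets. In particular $|X'|\sim|Y|$.*

*Proof.* Choose an internal set containing $\lfloor |E|/2\rfloor$ points of each fibre $E$ of $\eta$. It differs from every union of fibres in at least $\sum_E\lfloor |E|/2\rfloor$ points. By surjectivity, this sum is $o(|Y|)$. Hence $\eta$ is injective on a conull internal set. Let $J$ be the image of that set.

For $g\in\mathrm{Sym}(X')$, admissibility gives
$$\mu(\eta^{-1}gJ)=\mu(f^{-1}gJ)=\mu(f^{-1}J)=1.$$
Thus $|gJ\cap J|\sim|J|$. We can choose $g$ with $|gJ\cap J|=\max(0,2|J|-|X'|)$. It follows that $|X'|\sim|J|$. ∎

## 3. Proof of Theorem A

Let $|X|=N$ and $|Y|=M$, and write $S=S(N)$ and $\mathcal B=\mathcal B(X)$. We work in the two-sorted metric structure $(S,\mathcal B)$, with the group operations, the Boolean operations, the measure and the action.

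Every group isomorphism $\theta:S(N)\to S(M)$ extends to this structure. To see this, note that the points moved by a permutation split into three sets, each disjoint from its image. So $S$ acts faithfully on $\mathcal B$, and $d(g,1)=\mu(\operatorname{supp}g)$. Also, every nonzero element of $\mathcal B$ supports a nontrivial involution.

By [Fr, 384D], an isomorphism between two automorphism groups of complete Boolean algebras with this last property is implemented by a Boolean isomorphism. That isomorphism preserves partitions into $q$ translates of one set. Hence it preserves $\mu$, and therefore $d$.

### 3.1 Functions with values in a large field

**Lemma 3.1.** *Let $\pi:X\to Z$ be internal. There are finitely many fibre-preserving $g_i\in\mathrm{Sym}(X)$ with the following property. Any internal function $u$ on $X$ that satisfies $u\circ g_i=u$ almost everywhere, for all $i$, agrees almost everywhere with an internal function of $\pi$.*

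*Proof.* There are absolute constants $r,h>0$ such that every finite set carries $r$ permutations whose Schreier graph has edge expansion at least $h$. Choose such permutations on each fibre.

Within a fibre, every level set of $u$ other than a largest one occupies at most half the fibre. So the number of points outside a largest level set is at most $2/h$ times the number of edges on which $u$ changes. Sum over the fibres. ∎

The algebra $\mathcal B_\pi$ of classes of unions of fibres is therefore definable. Its pointwise stabilizer is a zero set, and equals
$$S_\pi=\{g\in S:\pi\circ g=\pi\text{ a.e.}\}.$$
Indeed, a random union of fibres separates two points in different fibres with probability $1/2$.

Put $k=\lfloor\frac14\log_2N\rfloor$ and $K=\mathbb F_{2^k}$. Fix an internal basis $e_1,\dots,e_k$ over $\mathbb F_2$, with dot product $\langle\cdot,\cdot\rangle:K^2\to\mathbb F_2\subset K$. Let $H$ be the space of internal functions $X\to K$ modulo null sets, with the Hamming metric.

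**Lemma 3.2.** *The space $H$ is an imaginary sort of $(S,\mathcal B)$. The following maps have definable graphs: addition, the action $(u,g)\mapsto u\circ g$, the map $B\mapsto1_B$, and the pointwise application of any fixed internal $\mathbb F_2$-bilinear map $\beta:K^2\to K$.*

*Proof.* Call a map from $X$ to $K$ or $K^2$ *uniform* if its distribution is infinitely close to uniform in total variation. Two uniform maps with the same target differ, almost everywhere, by precomposition with a permutation.

If $u$ is arbitrary, $a$ is uniform and $r:X\to K$ is uniformly random, then $(r+u,a)$ is uniform with probability infinitely close to $1$. Indeed, by Cauchy–Schwarz, its distribution differs from its mean distribution by $O(|K|/\sqrt N)$ in expectation. In particular, every $u=r+(r+u)$ is a sum of two uniform functions.

Fix a uniform pair $(\xi,\zeta)$. We present $H$ as a quotient of $S^2$ by $(g,h)\mapsto\xi\circ g+\xi\circ h$, and check that the required relations pull back to zero sets.

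The uniform functions are the functions $\xi\circ g$, and $\xi\circ g=\xi\circ h$ means $gh^{-1}\in S_\xi$. So the following relation on uniform functions is a zero set:
$$\mathsf T(a,b,c):\qquad \exists g\quad (a,b,c)=(\xi,\zeta,\xi+\zeta)\circ g .$$
It says that $(a,b)$ is uniform and $c=a+b$.

For uniform $a_1,\dots,a_n$, we have $a_1+\dots+a_n=0$ if and only if there are uniform $r_0,\dots,r_n$ with $r_n=r_0$ and $\mathsf T(r_{i-1},a_i,r_i)$ for all $i$. For the forward direction, choose $r_0$ at random. Since the characteristic is two, this handles equality, addition and the action on $H$.

Next, $w=\beta(u,v)$ if and only if there are $a_i,b_j,g_{ij}$, for $i,j\in\{1,2\}$, such that
$$u=a_1+a_2,\quad v=b_1+b_2,\quad (a_i,b_j)=(\xi,\zeta)\circ g_{ij},\quad w=\sum_{i,j}\beta(\xi,\zeta)\circ g_{ij}.$$
Here $\beta(\xi,\zeta)$ is a parameter, and witnesses again exist by random choice.

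Fix $B_0$ of measure $1/2$. Every $B$ is a symmetric difference of two sets of measure $1/2$. So $u=1_B$ if and only if, for some $g,h$,
$$B=g^{-1}B_0\triangle h^{-1}B_0,\qquad u=1_{B_0}\circ g+1_{B_0}\circ h.$$

Finally, $d(u,0)\le t$ if and only if $u=u1_B$ for some $B$ with $\mu(B)\le t$. Likewise, $d(u,0)\ge t$ if and only if $uv=1_B$ for some $v$ and some $B$ with $\mu(B)\ge t$. So the metric is a predicate, and $H$ is an imaginary sort.

The expansion $(S,\mathcal B,H)$ is itself a metric ultraproduct. Lemma 2.1 therefore applies to internal sets of functions $X\to K$, and shows that the graphs above are definable. ∎

Call an internal surjection $X\to Z$ *balanced* if its fibre sizes differ by a factor of at most two. Pullback along a balanced map identifies the internal functions $Z\to K$, modulo null sets, with a subset $H(Z)\subseteq H$. This subset is definable by Lemma 3.1. In particular, the set $K$ of constants is discrete and definable.

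The set $\{e_1,\dots,e_k\}$ is definable too. If $*$ denotes the coordinatewise product, it consists of those $a\in K$ with $d(a,0)=1$ and $a*\lambda\in\{0,a\}$ for all $\lambda\in K$.

### 3.2 Circuits

We use the following theorem of Dinur [Di, Corollary 8.4], which builds on [BS]; see also [GoM].

**Short assignment testers.** *There are a finite alphabet $\Sigma\supseteq\{0,1\}$, a real $\gamma>0$ and an integer $c$ with the following property. Take a Boolean circuit of sufficiently large size $s$, with input variables $V_0$ and a nonempty set $P$ of accepted inputs. Then there are variables $V\supseteq V_0$ and a list of at most $s(\log s)^c$ constraints, each on two $\Sigma$-valued variables, such that:*

- *every $a\in P$ has an extension to $V$ satisfying all the constraints;*
- *every extension of any $a\in\{0,1\}^{V_0}$ violates at least a fraction $\gamma\, d(a,P)$ of the constraints, where $d$ is normalized Hamming distance.*

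**Lemma 3.3.** *Let $\pi:X\to Z$ be balanced and let $r$ be standard. Suppose that a nonempty set $P\subseteq(\mathbb F_2^Z)^r$ is recognized by an internal circuit of size $s$, where $s(\log s)^c\le N$. Then the image of $P$ in $H(Z)^r$ is definable.*

*Proof.* Apply the theorem with $V_0=Z\times\{1,\dots,r\}$. We may assume that every constraint rejects non-Boolean values of any input variable it reads.

Choose a balanced map from $X$ to the list of constraints. Let $p_{r+1}(x),p_{r+2}(x)\in V$ be the variables of the constraint assigned to $x$. For $i\le r$, put $p_i(x)=(\pi(x),i)$.

Regard $\Sigma$-valued functions as finite partitions in $\mathcal B$. Consider tuples $(w_1,\dots,w_{r+2})$ of such functions, the first $r$ of them Boolean, that satisfy:

1. for some internal $w:V\to\Sigma$, we have $w_i=w\circ p_i$ almost everywhere for all $i$;
2. for almost all $x$, the pair $(w_{r+1}(x),w_{r+2}(x))$ satisfies the constraint assigned to $x$.

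Condition 2 defines a zero set, because there are only finitely many binary relations on $\Sigma$.

For condition 1, apply Lemma 3.1 to the map $X\times\{1,\dots,r+2\}\to V$ given by the $p_i$. The condition becomes invariance under finitely many permutations. Each of these is a finite union of partial bijections between copies of $X$, and each partial bijection extends to an element of $\mathrm{Sym}(X)$. So condition 1 is a finite system of equations with parameters.

By the two properties of the tester, the projection of this zero set to $(w_1,\dots,w_r)$ is exactly the image of $P$. ∎

### 3.3 Removing the logarithmic loss

Let $X\to Z$ be balanced. A *good code* on $Z$ is an internal subspace $D\le\mathbb F_2^Z$ whose nonzero words have relative weight at least some real $\delta>0$. We identify it with its discrete image in $H(Z)$. Put
$$D^+=\{w\in K^Z:\ \langle w,\lambda\rangle\in D\text{ for every }\lambda\in K\}.$$
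This set is also discrete.

**Lemma 3.4.** *If a good code $D$ is definable, then so is $D^+$.*

*Proof.* We show that $D^+$ is the zero set
$$\{[w]\in H(Z):\ [\langle w,\lambda\rangle]\in D\text{ for all }\lambda\in K\}.$$
Given $[w]$ in this set, let $c_\lambda$ be the codeword nearest to $\langle w,\lambda\rangle$. The map $\lambda\mapsto c_\lambda$ is internal. It is additive, because infinitely close codewords are equal. Hence $c_\lambda=\langle w',\lambda\rangle$ for some $w'\in D^+$. Now
$$d(w,w')=2\,\mathbb E_\lambda\, d(\langle w,\lambda\rangle,c_\lambda).$$
The right side is infinitesimal, since a hyperfinite average is at most its largest term. ∎

**Proposition 3.5.** *The internal sets $X$, $\mathcal P(X)$ and $\mathrm{Sym}(X)$ have discrete definable copies in powers of $H$. Membership, the action on $X$, and the quotient map $\mathcal P(X)\to\mathcal B$ are definable for these copies.*

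*Proof.* By the Gilbert–Varshamov bound, there is an internal list $(\lambda_t)_{t\in T}$ in $K$, with $|T|=O(k)$, such that $a\mapsto(\langle a,\lambda_t\rangle)_t$ maps $K$ injectively onto a good code. Include $e_1,\dots,e_k$ in the list, and let $T_0$ be the set of their positions.

Put $b=c+2$, a standard integer. Choose $\ell$ with $N/2<2^\ell|T|^b\le N$. Set
$$Z_0=\mathbb F_2^\ell,\qquad Z_j=Z_0\times T^j\quad(j\le b).$$
Fix a surjection $X\to Z_b$ with fibres of size at most two. All the induced maps $X\to Z_j$ are balanced.

*The initial code.* By [Ga], there is a good code $D_0$ on $Z_0$, of dimension at least a positive real multiple of $2^\ell$, defined by $O(2^\ell)$ parity checks of bounded weight. Choose an internal $I_0\subseteq Z_0$ such that restriction $D_0\to\mathbb F_2^{I_0}$ is bijective.

Represent $z\in Z_0$ by the linear function $\alpha(z):y\mapsto z\cdot y$. Distinct such functions differ on half of $Z_0$. The sets
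$$D_0,\qquad \alpha(I_0),\qquad \{(w,\alpha(z)):w\in D_0,\ z\in I_0,\ w(z)=\epsilon\}\quad(\epsilon=0,1)$$
have circuits of size $O(\ell2^\ell)$. Such a circuit checks the parities, reads $z$ from the values of $\alpha(z)$ on a basis, verifies its other values, and looks up position $z$.

Since $\ell^{c+1}2^\ell=O(N/k)$, Lemma 3.3 applies. Thus $D_0$, the copy $\alpha(I_0)$ of $I_0$, and evaluation $D_0\times I_0\to\mathbb F_2$ are definable.

*Tensoring.* For $w\in D_j^+$, define
$$(\Lambda_jw)(z,t)=\langle w(z),\lambda_t\rangle,\qquad D_{j+1}=\Lambda_j(D_j^+).$$
Lower bounds on relative weights multiply, so $D_{j+1}$ is a good code on $Z_{j+1}$. The bijection $\Lambda_j$ is the pointwise pairing with one fixed element of $H$. By induction and Lemma 3.4, all the sets $D_j,D_j^+$ and the maps $\Lambda_j$ are definable.

Put $I_j=I_0\times T_0^j$, and identify it with the discrete definable set $\alpha(I_0)\times\{e_1,\dots,e_k\}^j$. By induction, the restrictions $D_j\to\mathbb F_2^{I_j}$ and $D_j^+\to K^{I_j}$ are bijective. Evaluation on $I_j$ is also definable by induction. Indeed, for $w\in D_j^+$ and $v\in D_{j+1}$,
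$$w(z)=a\iff\forall\lambda\in K\quad \langle w,\lambda\rangle(z)=\langle a,\lambda\rangle,$$
$$v(z,e_i)=\langle(\Lambda_j^{-1}v)(z),e_i\rangle .$$

*Covering $X$.* Regard $I=I_b$ as a subset of $X$, using a section of $X\to Z_b$. Since $b$ is standard, $\mu(I)>0$. Partition $X$ into finitely many internal sets $X_1,\dots,X_n$, and choose $g_i\in\mathrm{Sym}(X)$ with $g_iX_i\subseteq I$.

Every nonempty internal subset of the discrete copy of $I$ is definable, being a level set of a codeword. So the disjoint union of the sets $g_iX_i$, tagged by distinct constants, is a discrete definable copy of $X$.

Encode an internal $u:X\to K$ by the unique tuple $(w_i)\in(D_b^+)^n$ such that $w_i(g_ix)=u(x)$ for $x\in X_i$ and $w_i=0$ on the rest of $I$. These tuples form a discrete definable set. Evaluation $(u,x)\mapsto u(x)$ is definable. So is the quotient map, because
$$[u]=\sum_i1_{X_i}\cdot(w_i\circ g_i)\quad\text{in }H.$$

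The $\{0,1\}$-valued functions give $\mathcal P(X)$. Finally, fix an internal injection $\iota:X\to K^5$, and encode $g\in\mathrm{Sym}(X)$ by $\iota\circ g$. The functions obtained in this way are exactly those with the same range as $\iota$. This is a zero-set condition, by quantification over the copy of $X$. The action is defined by $g(x)=y\iff(\iota\circ g)(x)=\iota(y)$. ∎

### 3.4 Lifting an isomorphism

**Lemma 3.6.** *Let $X'$ be hyperfinite. Suppose that an internal map $\phi:\mathcal P(X')\to\mathcal P(Y)$ induces a unital Boolean homomorphism into $\mathcal B(Y)$. Then there is an internal $\eta:Y\to X'$ with $[\phi(B)]=[\eta^{-1}B]$ for all $B$.*

*Proof.* By [BLR], a function $\mathbb F_2^n\to\mathbb F_2$ that fails additivity on a fraction $\varepsilon$ of pairs is $O(\varepsilon)$-close to a linear function. For each $y$, choose a parity function $\chi_{J_y}(B)=|B\cap J_y|\bmod2$ nearest to $B\mapsto1_{\phi(B)}(y)$. Put $\psi(B)=\{y:\chi_{J_y}(B)=1\}$.

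Averaging over $y$ shows that the expected distance between $\phi(C)$ and $\psi(C)$, for uniformly random $C$, is infinitesimal. Given $B$, we can therefore choose $C$ such that $[\phi]$ and $[\psi]$ agree at both $C$ and $B\triangle C$. By additivity, $[\phi(B)]=[\psi(B)]$.

Unitality now gives $J_y\ne\emptyset$ for almost all $y$. If $|J|\ge2$, then $\chi_J(B\cap C)+\chi_J(B)\chi_J(C)$ is a nonzero bilinear form, so it is nonzero with probability at least $1/4$. Multiplicativity therefore gives $|J_y|=1$ for almost all $y$. Define $\eta$ by $J_y=\{\eta(y)\}$ at these points, and arbitrarily elsewhere. ∎

*Proof of Theorem A.* Extend $\theta$ to $(S,\mathcal B)$ and to the imaginary sort $H$. Apply it to the sets of Proposition 3.5. By Lemma 2.1, the copy of $X$ is carried to a hyperfinite set $X'$. Let $f:X\to X'$ be the resulting bijection.

By the same lemma, $\{f(B):B\in\mathcal P(X)\}$ is an internal family of subsets of $X'$. It contains $\emptyset$ and is closed under adding a point, so it is $\mathcal P(X')$. Similarly, $f\,\mathrm{Sym}(X)f^{-1}$ is an internal group containing all transpositions, so it is $\mathrm{Sym}(X')$. Thus $f$ is admissible.

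The homomorphism $f(B)\mapsto\theta[B]$ has definable graph, so it has an internal lift. Lemma 3.6 gives an internal $\eta:Y\to X'$ with
$$\theta[B]=[\eta^{-1}f(B)].$$
By Lemma 2.3, $M'=|X'|\sim M$. We can enumerate $X'$ so that $\eta$ is the identity off a null set. Then $\theta[g]$ and $[fgf^{-1}]$ act identically on $\mathcal B(Y)$, so they are equal.

The converse implication is Lemma 2.2. ∎

## 4. Proof of Theorem B

Write $R=R(N)$ and $F=\mathbb C^{\mathcal U}$. Let $A\subset R$ be the image of the diagonal matrices. In this section $\operatorname{rk}$ is unnormalized rank. For subspaces, put
$$\operatorname{dist}(W,W')=\dim(W+W')-\dim(W\cap W').$$

### 4.1 The diagonal is definable

The first lemma is a linear-bound version of a result of Kazhdan and Polishchuk [KP]; see also [PR].

**Lemma 4.1.** *Let $\Gamma\le\mathrm{GL}(V)$ be finite, where $V=\mathbb C^n$. If $\operatorname{rk}(gx-xg)\le r$ for all $g\in\Gamma$, then $\operatorname{rk}(x-y)\le2r$ for some $y$ commuting with $\Gamma$.*

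*Proof.* Let $W\le V\oplus V$ be the graph of $x$, so that $\operatorname{dist}(W,gW)\le2r$. Put $\Phi(E)=\mathbb E_g\operatorname{dist}(E,gW)$. Since $\operatorname{dist}(E,W)=2\dim(E+W)-\dim E-\dim W$, we have
$$\Phi(E+E')+\Phi(E\cap E')\le\Phi(E)+\Phi(E').$$
So the minimizers of $\Phi$ are closed under sums, and the largest minimizer $E$ is invariant. Hence $\operatorname{dist}(E,W)=\Phi(E)\le\Phi(W)\le2r$.

The space $E\cap(0\oplus V)$ has dimension at most $\dim E-\dim(E\cap W)$. An invariant complement to it in $E$ is the graph of an equivariant partial map. Extend this map equivariantly to $y:V\to V$. Then $x$ and $y$ agree on a subspace of dimension at least $2\dim(E\cap W)-\dim E\ge n-2r$. ∎

Taking for $\Gamma$ the signed permutation matrices, we see that the centre of $R$ is $F$. So $F$ is discrete and definable.

The next lemma combines the passage from spectral gap to dimension expansion [LZ] with the classical convexity of the moment map on a torus orbit.

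**Lemma 4.2.** *Let $V=V_1\oplus\dots\oplus V_m$ be an orthogonal sum of $d$-dimensional Hilbert spaces, with projections $p_i$. Let $u_1,u_2$ be unitaries preserving every $V_i$. Suppose that*
$$\|y-\mathsf Ey\|_{HS}^2\le\kappa\sum_{j=1}^2\|u_jyu_j^*-y\|_{HS}^2$$
*for all operators $y$, where $\mathsf E$ is the orthogonal projection onto $\operatorname{span}\{p_i\}$. If $\operatorname{dist}(u_jW,W)\le r$ for $j=1,2$, then $\operatorname{dist}(W,V_B)\le12\kappa r$ for some $V_B=\bigoplus_{i\in B}V_i$.*

*Proof.* For $t\in\mathbb R^m$, the space $W_t=(\sum e^{t_i}p_i)W$ satisfies the same hypothesis as $W$. Let $P_t$ be its orthogonal projection, and put $a_i(t)=\operatorname{Tr}(P_tp_i)$.

The operator $u_jP_tu_j^*-P_t$ is a contraction of rank at most $r$. Also, $\|P_t-\mathsf EP_t\|_{HS}^2=\sum_ia_i(1-a_i/d)$. Consequently $a=a(t)$ satisfies
$$\sum_i\min(a_i,d-a_i)\le4\kappa r.\tag{1}$$

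Choose orthonormal bases of the $V_i$, indexed by disjoint sets $X_i$. Let $w_J$ be the Plücker coordinates of $W$, and put $\nu(J)=(|J\cap X_i|)_i$. By Cauchy–Binet,
$$a(t)=\frac{\sum_J|w_J|^2e^{2t\cdot\nu(J)}\,\nu(J)}{\sum_J|w_J|^2e^{2t\cdot\nu(J)}}.$$
Every point $a$ in the relative interior of $Q=\operatorname{conv}\{\nu(J):w_J\ne0\}$ occurs in this way. To see this, minimize $\sum_J|w_J|^2e^{2t\cdot(\nu(J)-a)}$ over $t$ parallel to $Q$. Thus (1) holds throughout $Q$.

Applying (1) to midpoints shows that $Q$ has $\ell^1$-diameter at most $8\kappa r$. So all of $Q$ lies within $12\kappa r$ of a single vector $d1_B$. Writing $X_B=\bigcup_{i\in B}X_i$, we get $|J\triangle X_B|\le12\kappa r$ whenever $w_J\ne0$.

Choose such a $J$ maximizing $|J\setminus X_B|$. This maximum is the rank of the projection of $W$ to $V_B^\perp$. Hence $\dim(W\cap V_B)=|J\cap X_B|$, and $\operatorname{dist}(W,V_B)=|J\triangle X_B|$. ∎

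As [AT2] does in the tracial setting, we recover the diagonal from several coarser partitions.

**Proposition 4.3.** *The subring $A$ is definable and maximal commutative.*

*Proof.* By the prime number theorem, we may change $N$ by $o(N)$ and assume that $N=m(p+1)$, where $p$ is prime and $m=(p-3)/2$. This changes neither $R$ nor $A$.

The group $\mathrm{SL}_2(\mathbb F_p)$ has $m$ inequivalent irreducible unitary representations of dimension $p+1$. Let $u_1,u_2$ be the images of the two standard elementary generators in their direct sum. By Selberg's theorem [Lub, §4.4], these generators have a spectral gap that is uniform over all $p$ and all unitary representations. Applied to the conjugation representation, this gives the hypothesis of Lemma 4.2 with a standard $\kappa$.

Let $e\in R$ be an idempotent commuting with $[u_1]$ and $[u_2]$, and lift it to an idempotent matrix. By Lemma 4.2, its range and kernel are within $o(N)$ of sums of blocks. The range and kernel are complementary, so $e=[\sum_{i\in B}p_i]$ for some internal $B$. Thus the set of classes of sums of block projections is a zero set, hence definable.

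Index the coordinates by $(i,j)\in\mathbb Z/m\times\{0,\dots,p\}$. Consider the three partitions given by $i$, by $i+j$ and by $i+\lfloor j/m\rfloor$, taken modulo $m$. They are conjugate under permutations, and together they separate points. Their sums of block projections give three definable sets $\mathcal E_1,\mathcal E_2,\mathcal E_3\subset A$.

The matrices $(1-2e_1)(1-2e_2)(1-2e_3)$, where $e_s$ is a sum of block projections for the $s$-th partition, form a hyperfinite group. Its commutant is the diagonal algebra. By Lemma 4.1, $A$ is the commutant of $\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$ in $R$. Both assertions follow. ∎

### 4.2 The exact diagonal algebra

**Proposition 4.4.** *The internal $F$-algebra $F^N$ has a discrete definable copy in $R^6$. Its algebra operations and the quotient map $F^N\to A$ are definable.*

*Proof.* Put $\Omega_1=\{2,\dots,\lfloor N/2\rfloor+1\}\subset F$. Label the coordinates by $\Omega=\Omega_1\cup\Omega_1^{-1}$, adding the point $1$ if $N$ is odd. We regard $A$ as the ring of internal functions of $z\in\Omega$, modulo null sets.

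Put $D=\lfloor N/5\rfloor$, and let $\mathrm{Pol}_d$ be the space of internal polynomials of degree at most $d$. For $d\le4D$, evaluation embeds $\mathrm{Pol}_d$ as a discrete subset of $A$. We claim that $\mathrm{Pol}_d$ is definable for every $d<D$.

*Rational functions.* This step is the Berlekamp–Welch argument. Choose idempotent matrices $e,e'$ whose ranges in $F^\Omega$ are $\mathrm{Pol}_D$ and $\mathrm{Pol}_{2D}$. The zero set
$$Q=\{a\in A:(1-e')ae=0\}$$
contains $\mathrm{Pol}_D$.

Take a diagonal lift of $a\in Q$. Multiplication by it defines a map $\mathrm{Pol}_D\to F^\Omega/\mathrm{Pol}_{2D}$ of rank $r=o(N)$. This map kills a nonzero polynomial $q$ of degree at most $r$. Hence
$$a=p/q\ \text{ a.e.},\qquad\deg p\le2D,\quad\deg q=o(N).\tag{2}$$

*Removing finite poles.* Let $Q'$ be the set of $a\in Q$ such that
$$\forall\lambda\in F\ \ \exists g\in Q:\qquad a(z)=g(z+1)-\lambda g(z)\quad\text{a.e. on }\Omega_1.\tag{3}$$
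The shift is implemented almost everywhere by a permutation matrix, and $F$ is definable. So $Q'$ is a zero set. It contains $\mathrm{Pol}_{D-1}$: for such $a$, equation (3) has a solution in $\mathrm{Pol}_D$, by triangularity if $\lambda\ne1$ and by summation if $\lambda=1$.

Conversely, let $a\in Q'$, and represent $a$ and $g$ as in (2). After clearing denominators, (3) is a polynomial equation of degree at most $2D+o(N)$ that holds at $N/2-o(N)$ points. It is therefore an identity.

Suppose that $a$ has a pole of order $s$ at $z_0$. For each internal integer $j$, let $a_j$ and $g_j$ be the coefficients of $(z-z_0-j)^{-s}$ in the partial fraction expansions of $a$ and $g$. Then $a_j=g_{j+1}-\lambda g_j$. For $\lambda\ne0$, telescoping gives
$$\sum_ja_j\lambda^{-j}=0.$$
The $a_j$ do not depend on $\lambda$, and $a_0\ne0$. But a nonzero internal Laurent polynomial cannot vanish on all of $F^\times$. So $a$ has no finite pole, and
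$$\mathrm{Pol}_{D-1}\subseteq Q'\subseteq\mathrm{Pol}_{2D}.$$

*Fixing the degree.* Inversion permutes $\Omega$. For $d<D$ we have
$$\mathrm{Pol}_d=\{a\in Q':z^da(1/z)\in Q'\}.$$
Indeed, if $a,b\in\mathrm{Pol}_{2D}$ and $z^da(1/z)=b(z)$ almost everywhere, then multiplication by $z^{2D}$ gives a polynomial equation of degree at most $4D$. It is therefore an identity, which forces $\deg a\le d$. The other inclusion is immediate. Since $z^d$ is a single parameter, the claim follows.

*Interpolation.* Partition $\Omega$ into six internal sets $C_i$ of nearly equal size, so that $|C_i|<D$. Encode $v\in F^\Omega$ by its interpolation polynomials $v_i\in\mathrm{Pol}_{|C_i|-1}$ on these sets. This gives a discrete definable copy of $F^\Omega$.

Addition and scalar multiplication are inherited from $R^6$. Put $\Pi_i=\prod_{x\in C_i}(z-x)$. Then $uv=w$ if and only if $u_iv_i-w_i\in\Pi_i\,\mathrm{Pol}_{D-1}$ for all $i$. All degrees here are at most $2D$, so these equations may be read in $A$. The quotient map is $v\mapsto\sum_i1_{C_i}v_i$. ∎

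### 4.3 Semialgebraic approximate representations

Put $F'=\mathbb C^{\mathcal V}$.

**Proposition 4.5.** *Let $m\in\mathbb N^{\mathcal V}$. Suppose that a unital $F'$-algebra homomorphism $(F')^m\to R(M)$ has an internal lift $\phi$ that is semialgebraic at each index. Then it is conjugate in $R(M)$ to $x\mapsto[\operatorname{diag}(x\circ\eta)]$, for some internal $\eta:\{1,\dots,M\}\to\{1,\dots,m\}$.*

*Proof.* We first make the lift linear, and then factor it through an exact representation.

*Linearization.* Let $r$ be the largest rank of a matrix of the form $\phi(x+y)-\phi(x)-\phi(y)$ or $\phi(\lambda x)-\lambda\phi(x)$. This maximum is attained, so $r=o(M)$.

Work at one index. A semialgebraic map is real-differentiable at some point $x_0$. Let $L_0$ be the derivative of $\phi$ there. For real $t\ne0$,
$$\operatorname{rk}\Big(\frac{\phi(x_0+tx)-\phi(x_0)}t-\phi(x)\Big)\le2r.$$
Rank is lower semicontinuous, so $\operatorname{rk}(L_0(x)-\phi(x))\le2r$. The complex-linear map $L(x)=\frac12(L_0(x)-iL_0(ix))$ then satisfies $\operatorname{rk}(L(x)-\phi(x))\le5r$ for all $x$. So the homomorphism has an internal linear lift $L$.

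*Choosing a small support.* For internal $B\subseteq\{1,\dots,m\}$, let $\rho(B)$ be the largest rank of $L(x)$ with $x$ supported in $B$. For such $x$ we have $[L(x)]=[L(x)][L(1_B)]$. Hence $\rho(B)=\operatorname{rk}L(1_B)+o(M)$. It follows that the values of $\rho$ on any finite partition sum to $M+o(M)$. Put
$$\Delta(B)=\sum_{i=1}^m\big(\rho(B\cup\{i\})-\rho(B)\big).$$

Let $B_t$ contain each point independently with probability $t$, and put $h(t)=\mathbb E\rho(B_t)$. This is a nondecreasing polynomial function on $[0,1]$, with $h(0)=0$. Differentiation gives the Margulis–Russo formula
$$h'(t)=\sum_i\mathbb E\big[\rho(B_t\cup\{i\})-\rho(B_t\setminus\{i\})\big]\ge\mathbb E\Delta(B_t).$$

Fix a standard $q\ge2$. A random partition into $q$ classes shows that $h(1/q)=M/q+o(M)$. By the mean value theorem, some $t<1/q$ satisfies
$$\mathbb E\rho(B_t)\le M/q+o(M),\qquad\mathbb E\Delta(B_t)\le M+o(M).$$
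By Markov's inequality, $\rho(B_t)\le M/\sqrt q$ with probability at least $1-q^{-1/2}-o(1)$. Some $B$ in this event has $\Delta(B)\le M/(1-q^{-1/2})+o(M)$. Since $q$ is arbitrary, saturation gives a set $B$ with
$$\rho(B)=o(M),\qquad\Delta(B)\le M+o(M).$$

*Factorization.* Choose $y$ supported in $B$ with $\operatorname{rk}L(y)=\rho(B)$. Let
$$\bar L(x):\ker L(y)\to\operatorname{coker}L(y)$$
be the map induced by $L(x)$. Let $\epsilon_i$ be the $i$-th basis vector. For generic $s$, taking a Schur complement gives
$$\operatorname{rk}L(y+s\epsilon_i)\ge\operatorname{rk}L(y)+\operatorname{rk}\bar L(\epsilon_i).$$
Hence $\sum_i\operatorname{rk}\bar L(\epsilon_i)\le\Delta(B)$.

Factor each $\bar L(\epsilon_i)$ through a space $E_i$ whose dimension equals its rank. Put $E=\bigoplus E_i$, and let $\pi(x)$ act on $E_i$ by the scalar $x_i$. Then $\dim E\le M+o(M)$. Since $\rho(B)=o(M)$, there are linear maps $Q:(F')^M\to E$ and $P:E\to(F')^M$ with
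$$\operatorname{rk}\big(L(x)-P\pi(x)Q\big)=o(M)\quad\text{for all }x.$$

Taking $x=1$ gives $\dim E\sim M$. After adding or deleting $o(M)$ basis vectors of the spaces $E_i$, we may assume that $E=(F')^M$ and that $\pi$ is diagonal. Then $[P][Q]=1$. Both factors have full normalized rank, so they are mutually inverse units. ∎

*Proof of Theorem B.* We first reduce groups to rings. The theorem of Golubchik–Mikhalev and Zelmanov [GM, Ze] implies the following. If $R_1,R_2$ are rings containing $1/2$ and $\mathrm{GL}_3(R_1)\cong\mathrm{GL}_3(R_2)$, then central idempotents split the rings $\mathrm{Mat}_3(R_i)$ into a pair of isomorphic factors and a pair of anti-isomorphic factors.

Now $R(N)\cong\mathrm{Mat}_3(R(\lfloor N/3\rfloor))$, its centre is a field, and transposition is an anti-automorphism. Therefore
$$G(N)\cong G(M)\implies R(N)\cong R(M).\tag{4}$$

Let $\theta:R(N)\to R(M)$ be a ring isomorphism. It preserves decompositions of $1$ into $q$ conjugate orthogonal idempotents. By additivity and monotonicity, it preserves the normalized rank of every idempotent. Every element is a unit times an idempotent, so $\theta$ is isometric. It also maps the centre $F$ onto $F'$.

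Apply $\theta$ to the copy of $F^N$ from Proposition 4.4. By Lemma 2.1, the result is an internal commutative reduced $F'$-algebra. At almost every index it is a commutative reduced $\mathbb C$-algebra whose underlying set and operations are semialgebraic.

Such an algebra is finite-dimensional, because $\mathbb C^j$ cannot inject semialgebraically into a set of dimension less than $2j$. It is therefore semialgebraically isomorphic to a finite power of $\mathbb C$. We obtain $M'\in\mathbb N^{\mathcal V}$ and a ring isomorphism
$$\Theta:F^N\to(F')^{M'}$$
extending $\theta|_F$.

Let $f$ be the bijection of coordinates that $\Theta$ induces on minimal idempotents. Then $\Theta(v)=\theta\circ v\circ f^{-1}$. Choose an injective $\iota\in F^N$. A permutation $g$ is internal exactly when $\iota\circ g$ is internal. The same test applies on the other side with $\Theta(\iota)$. Hence $f$ is admissible.

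It remains to show that $M'\sim M$. The homomorphism $\Theta(v)\mapsto\theta[v]$ has definable graph, so Lemma 2.1(3) and Proposition 4.5 apply. After composing $\theta$ with an inner automorphism, we have
$$\theta[v]=[\operatorname{diag}(\Theta(v)\circ\eta)]$$
for an internal $\eta$. Thus $\theta(A)$ lies in the diagonal of $R(M)$. It equals that diagonal, because it is maximal commutative. On idempotents of $A$, the map $\theta$ is therefore a measure-preserving isomorphism of measure algebras, given by $[B]\mapsto[\eta^{-1}f(B)]$. Lemma 2.3 gives $M'\sim M$. ∎

## 5. Counting

Write $\underline N=\{0,\dots,N-1\}$, equipped with its order and the ternary relations $x+y=z$ and $xy=z$.

**Lemma 5.1.** *If $\mathrm{Sym}(N)\cong\mathrm{Sym}(M')$, there is an admissible isomorphism $f:\underline N\to\underline{M'}$. If a strictly increasing sequence $(b_j)$ is defined in both structures by the same first-order recursion, then $f(b_j)=b_{f(j)}$ whenever either side is defined.*

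*Proof.* Take an admissible $f$ from Lemma 2.2. It preserves internal sets and permutations, hence internal partial injections.

The cycle $x\mapsto x+1\bmod N$ has no proper nonempty invariant internal subset. So it is carried to an $M'$-cycle. After composing with an internal permutation, we may assume that $f(0)=0$ and that $f$ intertwines the two successor cycles.

The interval $[0,a]$ is the smallest internal set that contains $a$ and the predecessor of each of its nonzero elements. So $f$ preserves the order.

An increasing sequence defined by recursion, and continued for as long as possible, is the unique internal partial injection satisfying that recursion. Apply this first to $x\mapsto a+x$, then to $x\mapsto ax$ for $a\ge1$, and finally to $(b_j)$. ∎

*Proof of Theorem C.* In each of the four families, an isomorphism implies
$$\mathrm{Sym}(N)\cong\mathrm{Sym}(M')\quad\text{for some }M'\sim M.\tag{5}$$
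For $S$, $G$ and $R$, this follows from Theorems A and B.

For $U$ we use two known results. First, $\mathrm{II}_1$ factors with isomorphic unitary groups are linearly or conjugate-linearly $*$-isomorphic [Dy]. For tracial matrix ultraproducts, entrywise conjugation converts the second case into the first. Second, an isomorphism of tracial matrix ultraproducts sends the diagonal to a unitary conjugate of the diagonal. The unitary normalizer of the diagonal, modulo the diagonal unitaries, is $S(N)$ [AT2, Theorem C(1) and §3.3]. So $U(N)\cong U(M)$ implies $S(N)\cong S(M)$, and Theorem A gives (5).

Now suppose that $k_n\le\Phi(n)$, with $\Phi$ computable. By the Davis–Putnam–Robinson–Matiyasevich theorem, the graph of $\Phi$ is defined by an existential formula $\psi(x,y)$ in the relational language of arithmetic.

Put $b_0=1$. Let $b_{j+1}$ be the least $b\ge2b_j$ such that $\exists y\,\psi(b_j,y)$ holds with $y$ and all other witnesses below $b$. Then
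$$b_j\le k_{b_j}\le\Phi(b_j)<b_{j+1}.$$
Put $h(n)=\max\{j:b_j\le n\}$, so that $h(k_{b_j})=j$.

The residues of $h(N)$ modulo the standard positive integers define an element $\tau(N)$ of the profinite completion $\widehat{\mathbb Z}$. If (5) holds, Lemma 5.1 gives $f(h(N-1))=h(M'-1)$. These two numbers therefore have the same residues.

Since $b_{j+1}\ge2b_j$ and $M'\sim M$, we have
$$|h(N)-h(N-1)|\le1,\qquad|h(M)-h(M'-1)|\le1.$$
So the class of $\tau(N)$ in $\widehat{\mathbb Z}/\mathbb Z$ is an isomorphism invariant in all four families.

The sequence $h(k_n)$ takes every nonnegative integer value. Hence every element of $\widehat{\mathbb Z}$ is its limit along some nonprincipal ultrafilter. As $|\widehat{\mathbb Z}/\mathbb Z|=\mathfrak c$, there are at least $\mathfrak c$ isomorphism types.

Under CH, all these ultraproducts are saturated of density $\aleph_1$. They are therefore determined by their continuous theories, of which there are at most $\mathfrak c$. If CH fails, the number is $2^{\mathfrak c}$ for $S$, $U$ and $R$ by [Lu], and then for $G$ by (4). ∎

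*Proof of Theorem D.* By Theorems A and B, (5) holds. Take $f$ from Lemma 5.1, and fix a standard integer $a\ge2$. Then $f$ sends the largest power $P$ of $a$ below $N$ to the largest power $P'$ of $a$ below $M'$.

The map $f$ also sends $N-1$ to $M'-1$, preserves order, and commutes with $x\mapsto p\lfloor x/q\rfloor$ for standard $p\le q$. Consequently
$$\operatorname{st}(P/N)=\operatorname{st}(P'/M')\in[1/a,1].$$
Hence $t=\operatorname{st}(P'/P)\in a^{\mathbb Z}$. Taking $a=2$ and $a=3$ gives $t=1$.

Finally, a corner of normalized rank $t>0$ is isomorphic to $R(\lfloor tN\rfloor)$, and $\mathrm{Mat}_q(R(N))\cong R(qN)$. ∎

**Corollary 5.2.** *The metric groups $S(N)$ and $S(M)$ are elementarily equivalent if and only if the ordinary groups $\mathrm{Sym}(N)$ and $\mathrm{Sym}(M')$ are elementarily equivalent for some $M'\sim M$. Along any sequence as in Theorem C, each of the families $S$, $G$ and $R$ realizes $\mathfrak c$ continuous theories.*

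*Proof.* If $S(N)\equiv S(M)$, the metric Keisler–Shelah theorem [BBHU, §5] gives isomorphic ultrapowers. Theorem A applies to these, because it allows arbitrary index sets. It yields $M''$ in an ultrapower of $\mathbb N^{\mathcal V}$, with $M''/M$ infinitely close to $1$ and $\mathrm{Sym}(M'')\equiv\mathrm{Sym}(N)$.

These are countably many internal conditions on $M''$. By Łoś's theorem and saturation, they are realized in $\mathbb N^{\mathcal V}$. The converse follows from the ordinary Keisler–Shelah theorem and Lemma 2.2.

The invariant $\tau(N)$ does not change on passing to an ultrapower. By Keisler–Shelah and Theorems A and B, its class in $\widehat{\mathbb Z}/\mathbb Z$ is therefore determined by the continuous theory of $S(N)$, $G(N)$ or $R(N)$. ∎

## References

[AG] H. Ando and I. Goldbring, *Matrix ultraproducts have trivial fundamental group*, arXiv:2611.18328.

[AP] G. Arzhantseva and L. Păunescu, *Linear sofic groups and algebras*, arXiv:1212.6780.

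[AT1] V. Alekseev and A. Thom, *On non-isomorphic universal sofic groups*, arXiv:2406.06741.

[AT2] V. Alekseev and A. Thom, *The metric theory of tracial matrix algebras does not converge*, arXiv:2611.22822.

[BBHU] I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, *Model theory for metric structures*, in London Math. Soc. Lecture Note Ser. 350, 2008.

[BLR] M. Blum, M. Luby and R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).

[BS] E. Ben-Sasson and M. Sudan, *Short PCPs with polylog query complexity*, SIAM J. Comput. 38 (2008).

[Di] I. Dinur, *The PCP theorem by gap amplification*, J. ACM 54 (2007).

[DT] B. De Bondt and A. Thom, *A universal sofic ultraproduct group with trivial outer automorphism group*, arXiv:2612.15138.

[Dy] H. A. Dye, *On the geometry of projections in certain operator algebras*, Ann. of Math. 61 (1955).

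[Fr] D. H. Fremlin, *Measure Theory, Vol. 3: Measure Algebras*, Torres Fremlin.

[Ga] R. G. Gallager, *Low-Density Parity-Check Codes*, MIT Press, 1963.

[GM] I. Z. Golubchik and A. V. Mikhalev, *Isomorphisms of the general linear group over an associative ring*, Vestnik Moskov. Univ. Ser. 1 Mat. Mekh. (1983), no. 3, 61–72.

[GoM] O. Goldreich and O. Meir, *Bridging a small gap in the gap amplification of assignment testers*, ECCC TR05-046, Comment 3 (2007).

[KP] D. Kazhdan and A. Polishchuk, *Almost invariant subspaces and operators*, arXiv:2107.08085.

[Lu] M. Lupini, *Logic for metric structures and the number of universal sofic and hyperlinear groups*, arXiv:1111.0729.

[Lub] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.

[LZ] A. Lubotzky and E. Zelmanov, *Dimension expanders*, J. Algebra 319 (2008).

[PR] A. Polishchuk and J. Ryan, *Almost invariant elements in modular lattices and subspaces*, arXiv:2612.00906.

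[RR] N. Ron-Zewi and R. Rothblum, *Local proofs approaching the witness length*, FOCS 2020.

[Th] S. Thomas, *On the number of universal sofic groups*, Proc. Amer. Math. Soc. 138 (2010).

[Ze] E. I. Zelmanov, *Isomorphisms of linear groups over an associative ring*, Siberian Math. J. 26 (1985), 515–530.
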